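\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Negative eigenvalues and $Q$-curvature]{Negative eigenvalues and $Q$-curvature\\ under $C^0$ limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that lower bounds on the $Q$-curvature of any order $2k\le n+1$ survive uniform limits of metrics. For scalar curvature this is a theorem of Gromov. We also show that the eigenvalues and the Yamabe constant of the conformal Laplacian, and of every subcritical GJMS operator, are upper semicontinuous in the $C^0$ topology. In a $C^0$ neighbourhood of any metric, a bound on the number of negative eigenvalues forces compactness of the conformal structures.
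\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The number of negative eigenvalues of the conformal Laplacian is a conformal invariant, and it is unbounded on every closed manifold $M$ of dimension $n\ge3$; see \cite{CGJP1} and also \cite{HP}. Gover, Hassannezhad, Jakobson and Levitin \cite{GHJL} asked what its growth means geometrically, and how it interacts with convergence in a completion of the space of conformal structures. We take up these questions for the uniform completion, and for operators of all orders.

Let $P_{k,g}=(-\Delta_g)^k+\cdots$ be the GJMS operator \cite{GJMS}. Thus $P_{1,g}=-\Delta_g+c_nR_g$, with $c_n=\frac{n-2}{4(n-1)}$, is the conformal Laplacian, and $P_{2,g}$ is the Paneitz operator. We write $\lambda_i(P_{k,g})$ for the eigenvalues in increasing order, and $\nu_k(g)$ for the number of negative ones. For $2k<n$ we put $2^\sharp=2n/(n-2k)$ and
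$$
Y_k(g)=\inf_{u\ne0}\ \|u\|_{L^{2^\sharp}(g)}^{-2}\int_M uP_{k,g}u\,dV_g .
$$
Up to a factor, $Y_1$ is the Yamabe constant. Metrics in the theorems are smooth unless stated otherwise, and $g$ is called \emph{$\eps$-close} to $b$ if $e^{-\eps}b\le g\le e^{\eps}b$.

The operator $P_{k,g}$ involves $2k$ derivatives of $g$. Nevertheless we have the following.

\begin{theorem}\label{thm:eig}
Let $1\le k<n/2$. There is $\eps_0=\eps_0(n,k)>0$ with the following property. If the metrics $g_j$ on a closed manifold are $\eps_0$-close to a metric $b$ and converge to $b$ in $L^1$, then for every $i$
$$
\limsup_{j\to\infty}\lambda_i(P_{k,g_j})\le\lambda_i(P_{k,b}),\qquad
\limsup_{j\to\infty}Y_k(g_j)\le Y_k(b).
$$
In particular, $\nu_k$ is lower semicontinuous in the $C^0$ topology.
\end{theorem}

There is a pointwise counterpart. The $Q$-curvature is $Q_{k,g}=(\frac n2-k)^{-1}P_{k,g}1$, defined for $n=2k$ by continuation in the dimension \cite{Br}.

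\begin{theorem}\label{thm:Q}
Let $n\ge3$ and $1\le k\le(n+1)/2$. There is $\eps_0=\eps_0(n,k)>0$ with the following property. Let $g_j$ be metrics on an $n$-manifold that are $\eps_0$-close to a metric $b$ and converge to $b$ in $L^1_{\rm loc}$. If $q$ is a continuous function and $Q_{k,g_j}\ge q$ for all $j$, then $Q_{k,b}\ge q$.
\end{theorem}

This statement is local, so it applies to every locally uniformly convergent sequence. It covers the fourth order $Q$-curvature in all dimensions $n\ge3$, and Branson's critical $Q$-curvature in all even dimensions $n\ge4$.

For $k=1$ and uniform convergence, Theorem \ref{thm:Q} is Gromov's $C^0$ limit theorem \cite{Gr}. Bamler \cite{Ba} reproved it with the Ricci flow, and it has since been extended in several directions; see for instance \cite{BG,Ha,LNN}. Gromov's proof uses minimal hypersurfaces and Bamler's uses the maximum principle. Neither tool is available for $k\ge2$, and we know of no earlier result of this kind for $Q$-curvature. As for Theorem \ref{thm:eig}, continuity of the eigenvalues was known in the $C^1$ topology for $k=1$ \cite{BD}, and the sets $\{\nu_k\ge m\}$ were known to be open in the $C^{2k}$ topology \cite{CGJP2}. For the Yamabe constant in the $C^2$ topology, see \cite{BB,GN}. Theorem \ref{thm:eig} appears to be new even for $k=1$.

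\begin{remark}\label{rem:constants}
The conformal Laplacian is an endpoint case. For $c\ne0$, the eigenvalues of $-\Delta_g+cR_g$ are upper semicontinuous in the $C^0$ topology if and only if $c\ge c_n$ (Proposition \ref{prop:threshold}). The monotonicity of the first eigenvalue under the Ricci flow proved in \cite{Pe,Cao} concerns the smaller range $c\ge1/4$.
\end{remark}

We turn to the meaning of $\nu_k$. It was observed in \cite{GHJL} that $\nu_1$ is bounded on certain precompact families of Yamabe metrics. The next theorem goes in the opposite direction: a bound on this one integer controls almost $k$ derivatives of the conformal structure.

\begin{theorem}\label{thm:compact}
Let $1\le k<n/2$, $1\le p<\infty$ and $0<s<k$. There is $\eps_0=\eps_0(n,k,p,s)>0$ with the following property. Let $g_j$ be metrics on a closed manifold $M$ that are $\eps_0$-close to a metric $b$ and satisfy $\nu_k(g_j)\le m$. Then, after passing to a subsequence, there are diffeomorphisms $\Psi_j$ isotopic to the identity, metrics $G_j\in\Psi_j^*[g_j]$, a measurable metric $G$, and a set $Z$ of at most $m$ points, such that
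$$
G_j^{\pm1}\to G^{\pm1}\ \text{ in }L^p(M),\qquad G_j\to G\ \text{ in }H^s_{\rm loc}(M\setminus Z).
$$
\end{theorem}

All three theorems come from one construction. We smooth the metric by the ascending gradient flow of a total $Q$-curvature. The Hessian of this functional is indefinite, so the flow is ill-posed as an initial value problem: one scalar component satisfies a backward parabolic equation. We prescribe that component at the final time and solve the coupled system. The integral monotonicity formula along the solution takes the place of the maximum principle.

Smoothing of continuous metrics by a gauged flow is due to Simon \cite{Si}, and its use in limit theorems to Bamler. The idea of pairing a forward flow with a backward weight is Perelman's \cite{Pe}, although in his case the flow of the metric decouples from the weight. Our function spaces are modelled on those of Koch--Tataru and Koch--Lamm \cite{KT,KL}.

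In Section \ref{sec:flat} we compute the Hessian. The flows are constructed in Section \ref{sec:curves}, and the monotonicity formula is proved in Section \ref{sec:mono}. Theorems \ref{thm:eig} and \ref{thm:Q} are proved in Section \ref{sec:limits}, and Theorem \ref{thm:compact} in Section \ref{sec:negative}.

\section{The total $Q$-curvature near a flat metric}\label{sec:flat}

We fix $n\ge3$ and $1\le k\le(n+1)/2$, drop the subscript $k$ from $P$ and $Q$, and put
$$
\mu=\frac n2-k,\qquad \beta=\frac1{2(n-1)}.
$$
The operator $P_g$ is natural and formally self-adjoint, and
\begin{equation}\label{eq:cov}
\int vP_{e^{2w}g}v\,dV_{e^{2w}g}=\int (e^{\mu w}v)P_g(e^{\mu w}v)\,dV_g .
\end{equation}
For a function $f$ we define a symmetric tensor $S_{g,f}$ by
\begin{equation}\label{eq:grad}
\frac d{dt}\int Q_g\,e^fdV_g=\int\big(\langle S_{g,f},\dot g\rangle_g+Q_g\dot f\big)e^fdV_g .
\end{equation}
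It is a universal polynomial in the curvature, $df$ and their covariant derivatives, with $2k$ derivatives in each term (the curvature counts as two). The tensor $S_g:=S_{g,0}$ is divergence free. It satisfies $\tr_gS_g=\mu Q_g$, and $S_{\lambda^2g}=\lambda^{2-2k}S_g$ for constant $\lambda$.

Let $I$ be the Euclidean metric. By diffeomorphism invariance and the conformal transformation law, the linearization of $Q$ at $I$ has symbol
\begin{equation}\label{eq:symbQ}
H\mapsto\beta|\xi|^{2k-2}\big(|\xi|^2\tr H-H(\xi,\xi)\big).
\end{equation}
The linearization of $S_{I,f}$ in $f$ is its adjoint, with symbol $\beta|\xi|^{2k-2}(|\xi|^2I-\xi\otimes\xi)$.

\begin{prop}\label{prop:symbol}
The linearization of $S_g$ at $I$ has symbol
$$
s_\xi(H)=-a|\xi|^{2k}H+l_\xi(H)\,I+\xi\odot Z_\xi(H),
$$
where $l_\xi$ and $Z_\xi$ are $O(n)$-equivariant and polynomial in $\xi$. Moreover $a>0$, and $l_\xi(I)=(a+\mu\beta)|\xi|^{2k}$.
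\end{prop}

Computations of this type appear in \cite{LY,Ma}. We include a proof, since everything depends on the sign of $a$.

\medskip\noindent{\bf Proof of Proposition \ref{prop:symbol}.}
By Weyl's invariant theory, $s_\xi(H)$ is a combination of
$$
H,\quad(\tr H)I,\quad H(\xi,\xi)I,\quad\xi\odot H\xi,\quad(\tr H)\,\xi\otimes\xi,\quad H(\xi,\xi)\,\xi\otimes\xi,
$$
multiplied by powers of $|\xi|^2$. This gives the stated form. The tensor $s_\xi(I)$ annihilates $\xi$, and by \eqref{eq:symbQ} its trace is $\mu\beta(n-1)|\xi|^{2k}$. It is therefore $\mu\beta|\xi|^{2k}$ times the projection onto $\xi^\perp$, which determines $l_\xi(I)$.

To find the sign of $a$, take $g=I+\eps H\cos x_1$ on a torus, where $H\neq0$ is constant and trace free and $H(\partial_1,\cdot)=0$. The average of $Q_g$ is $-\frac14a\eps^2|H|^2+O(\eps^3)$. For $k=1$ we have $S_g=\beta(\frac12Rg-{\rm Ric})$, so $a=\beta/2$.

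Let $k\ge2$ and $\mu\ne0$. Let $\rho^{-2}(d\rho^2+g_\rho)$ be the even formal Poincar\'e--Einstein metric with $g_0=g$ \cite{FG}, and put $\psi=\frac12\log\det g_\rho$. By \cite{GZ}, $P_g$ is the obstruction to solving the eigenvalue equation of this metric, with eigenvalue $n^2/4-k^2$, in the form $\rho^\mu F$. Explicitly, if $F$ is even in $\rho$, $F|_{\rho=0}=1$, and
\begin{equation}\label{eq:GZ}
\rho^2F''+(1-2k)\rho F'+\rho\psi'(\rho F'+\mu F)+\rho^2\Delta_{g_\rho}F
\end{equation}
is $O(\rho^{2k})$, then its coefficient of $\rho^{2k}$ is $(-1)^k4^{1-k}((k-1)!)^{-2}P_g1$.

The tangential Einstein equations give $g_\rho=I+\eps\phi(\rho)H\cos x_1+O(\eps^2)$, where $\phi''-(n-1)\phi'/\rho=\phi$. So $\phi=\sum\phi_j\rho^{2j}$ with $\phi_0=1$ and $2j(2j-n)\phi_j=\phi_{j-1}$. Hence $(-1)^j\phi_j>0$ for $j\le k-1$. The normal Einstein equation is
$$
\psi''-\psi'/\rho=-\tfrac14|g_\rho'|^2 .
$$
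Both $\psi$ and $F-1$ are $O(\eps^2)$. In the average over the torus of the coefficient of $\eps^2\rho^{2k}$ in \eqref{eq:GZ}, only the term $\mu\rho\psi'$ therefore contributes. We obtain
$$
a=\frac{4^{k-1}((k-1)!)^2}{k-1}\sum_{i+j=k,\ i,j\ge1}ij\,|\phi_i\phi_j|>0 .
$$
The right side is a rational function of $n$ for $n>2k-2$. By the definition of the critical $Q$-curvature, the formula also holds for $n=2k$. \qed

\section{Two curves of metrics}\label{sec:curves}

Let $(M,b)$ be closed. Norms, balls and $\nabla$ refer to $b$ unless indicated otherwise, and $\cA=(\nabla^*\nabla)^k$. Fix an integer $\ell$, to be chosen in Section \ref{sec:mono}. Our theorems are invariant under multiplying all the metrics by one constant. We may thus assume that $b$ has injectivity radius at least $10$, and that its curvature and as many of its derivatives as we need are bounded by a small number $\eps_1=\eps_1(n,k,\ell)$. In this section $C$ depends only on $n,k,\ell$, while $C_b$ may also depend on $b$.

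Every metric can be written uniquely as $g=e^{2w}b\,e^h$, with $h$ symmetric and trace free. We consider the two systems
\begin{align}
\partial_tg&=e^{2kw}S_g-e^{2w}S_b+\mathcal L_Xg\qquad(\text{only for }\mu>0),\tag{I}\\
\partial_tg&=S_{g,f}-S_b+\mathcal L_Xg,\qquad \partial_tf=Q_g-Q_b+X(f).\tag{II}
\end{align}
The subtracted terms make $g=b$, $f=0$ a stationary solution. The vector field $X$ is the linear combination of contractions of $\nabla^{2k-1}(h,w,f)$ that cancels the terms of the form $\xi\odot(\cdot)$ in the symbols of Section \ref{sec:flat}. This is DeTurck's trick.

Let $\cB h$ denote any linear combination of contractions of $\nabla^{2k}h$. By Proposition \ref{prop:symbol}, the linear principal part of (I) is
$$
\partial_th=-a\cA h,\qquad \partial_tw=\mu\beta\cA w+\cB h .
$$
For this system we put $y=h$ and $z=w$. The linear principal part of (II) is
$$
\partial_th=-a\cA h,\qquad\partial_tw=\mu\beta\cA w+\tfrac\beta2\cA f+\cB h,\qquad\partial_tf=\cA w+\cB h .
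$$
Let $\alpha_+>0>\alpha_-$ be the roots of $\alpha^2-\mu\beta\alpha-\beta/2$, and put $z=f+2\alpha_+w/\beta$ and $y=(h,w)$. The last two equations become
$$
\partial_tz=\alpha_+\cA z+\cB h,\qquad\partial_tw=\alpha_-\cA w+\tfrac\beta2\cA z+\cB h .
$$
In both cases the linear principal part is \emph{triangular}. It is forward parabolic in the components of $y$ and backward parabolic in the function $z$. We write $U=(y,z)$.

When written as equations for $U$, both systems are invariant under adding a constant to $z$. This is the purpose of the factor $e^{2kw}$ in (I). The remaining terms $\cN(U)$ of the equations are therefore of three types, with coefficients that depend smoothly on $y$ and do not involve $z$:
\begin{enumerate}
\item[(i)] $A(y)*\nabla^{2k}U$, with $A(0)=0$;
\item[(ii)] $A(y)*\nabla^{i_1}U*\cdots*\nabla^{i_m}U$, with $m\ge2$ and positive orders adding up to $2k$;
\item[(iii)] terms that contain the curvature of $b$, have at most $2k-2$ derivatives on $U$ in total, and vanish for $U=0$.
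\end{enumerate}
A term of type (i) is the divergence of $A(y)*\nabla^{2k-1}U$ plus a term of type (ii).

We work on $M\times[\tau,1]$, with $\tau>0$ small. All estimates will be independent of $\tau$. Put
$$
r=t^{1/2k},\qquad d\varpi=dV_b\,\frac{dt}t,\qquad J(u)^2=\sum_{j=1}^{2k}\iint|r^j\nabla^ju|^2d\varpi .
$$

\begin{definition}
For a tensor field $u$, let $[u]_j$ be the supremum over $(x,t)$ of its parabolic $C^{j+1/2}$ norm on $B(x,r)\times([t/2,2t]\cap[\tau,1])$, with space and time measured in units of $r$ and $t$. For the backward unknown $z$, which will always vanish at $t=1$, we first subtract the constant $z(x,t)$. Put
\begin{align*}
\|u\|_{\mathcal C_p}&=\sup_{x,\ \tau<\rho^{2k}\le1}\Big(\rho^{-n}\int_\tau^{\rho^{2k}}\!\!\int_{B(x,\rho)}|u|^pd\varpi\Big)^{1/p},\\
\|u\|_\cX&=[u]_{\ell+2k}+\sum_{j=1}^{2k}\|r^j\nabla^ju\|_{\mathcal C_2},\\
\|F\|_\cY&=[tF]_\ell+\|tF\|_{\mathcal C_2}+\inf\big(\|r^{2k-1}F_0\|_{L^\infty\cap\,\mathcal C_2}+\|tF_1\|_{L^\infty\cap\,\mathcal C_1}\big),
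\end{align*}
where the infimum is over all decompositions $F=\dv F_0+F_1$.
\end{definition}

Let $y_0$ be smooth initial data, and put $\eps=\|y_0\|_{L^\infty}$ and $\sigma=\|y_0\|_{L^2}$. We always take $\tau$ so small that
\begin{equation}\label{eq:tau}
\tau^{j/2k}|\nabla^jy_0|\le\eps\quad(j\le\ell+2k+1),\qquad\tau(\cA y_0,y_0)_{L^2}\le\sigma^2 .
\end{equation}

\begin{prop}\label{prop:exist}
If $\eps$ is smaller than a constant depending only on $n,k,\ell$, then each of the systems {\rm(I)} and {\rm(II)} has a solution with $y(\tau)=y_0$ and $z(1)=0$ such that
$$
\|U\|_\cX\le C\eps,\qquad\sup_t\|y(t)\|_{L^2}+J(U)\le C\sigma,\qquad\|z(\tau)\|_{L^1}\le C_b\sigma .
$$
\end{prop}

We first treat the linear equations. Below, $\alpha>0$ is one of the constants $a$, $\mu\beta$, $|\alpha_\pm|$, and $F=\dv F_0+F_1$.

\begin{prop}\label{prop:linear}
{\rm(a)} If $(\partial_t+\alpha\cA)y=F$ and $y(\tau)=y_0$, then $\|y\|_\cX\le C(\eps+\|F\|_\cY)$ and
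\begin{multline}\label{eq:forward}
\sup_t\|y\|_{L^2}^2+J(y)^2\le C\big((1+\tau\cA)y_0,y_0\big)_{L^2}\\
+C\iint\big(|tF|^2+|r^{2k-1}F_0|^2+|y||tF_1|\big)d\varpi .
\end{multline}
{\rm(b)} If $z$ is a function with $(\partial_t-\alpha\cA)z=F$ and $z(1)=0$, then $\|z\|_\cX\le C\|F\|_\cY$ and
$$
J(z)\le C\|tF\|_{L^2(\varpi)},\qquad\|z(\tau)\|_{L^1}\le C_b\|r^{2k-1}F_0\|_{L^2(\varpi)}+C\|tF_1\|_{L^1(\varpi)} .
$$
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop:linear}.}
To lighten the notation we take $\alpha=1$. We use the parabolic Schauder estimates and the standard bounds on the kernel $K_t$ of $e^{-t\cA}$ (see \cite{Ei}):
$$
|\nabla^jK_t(x,x')|\le Cr^{-n-j}\exp\big(-(d(x,x')/r)^{2k/(2k-1)}/C\big),\qquad j=0,1,\quad t\le1 .
$$

\emph{Integral estimates.} Put $\Theta=t\cA$ and $W=\int((\Theta^{1/k}+\Theta^2)y,y)_{L^2}\,dt/t$. For the forward equation and a function $\phi$ we have
$$
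\frac d{dt}(\phi(\Theta)y,y)+\frac1t\big((2\Theta\phi(\Theta)-\Theta\phi'(\Theta))y,y\big)=2(\phi(\Theta)y,F).
$$
Take $\phi(s)=2+2s-s^{1/k}$. Then $\phi\ge1$, $2s\phi-s\phi'\ge\frac1k(s^{1/k}+s^2)$, and $(\phi-2)^2\le C(s^{1/k}+s^2)$. We integrate in time. On the right, the part $\phi-2$ contributes at most $CW^{1/2}\|tF\|_{L^2(\varpi)}$. Since $(\Theta^{1/k}y,y)=\|r\nabla y\|_{L^2}^2$, an integration by parts shows that the constant part contributes at most
$$
CW^{1/2}\|r^{2k-1}F_0\|_{L^2(\varpi)}+C\iint|y||tF_1|\,d\varpi .
$$
Elliptic estimates give $J(y)^2\le C(W+\sup_t\|y\|_{L^2}^2)$, and \eqref{eq:forward} follows.

For the backward equation on $[\tau,t_1]$ we take $\phi(s)=s^{1/k}+s$. Now $2s\phi+s\phi'\ge\frac1k(s^{1/k}+s^2)$ and $\phi^2\le C(s^{1/k}+s^2)$. For functions, the elliptic estimates need no term of order zero. The same computation gives
\begin{equation}\label{eq:backward}
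J(z)^2\le C\big((1+t_1\cA)z(t_1),z(t_1)\big)_{L^2}+C\iint|tF|^2d\varpi .
\end{equation}
Finally, $z(\tau)=-\int_\tau^1e^{-(t-\tau)\cA}F\,dt$. The contribution of $F_1$ is bounded in $L^1$ by the kernel estimate. The contribution of $\dv F_0$ is bounded in $L^2$ by duality, because $\int_\tau^1(t\lambda)^{1/k}e^{-2(t-\tau)\lambda}dt/t\le C$ for all $\lambda\ge0$.

\emph{Pointwise estimates.} By linearity we may assume that $\eps+\|F\|_\cY\le1$. In Duhamel's formula for $y(t)$, the initial data contribute at most $C$, and $\dv F_0$ contributes at most $C\int_0^t(t-s)^{-1/2k}s^{1/2k-1}ds\le C$. For $F_1$ we use the pointwise bound when $s\ge t/2$. When $s<t/2$, we cover $M$ by balls of radius $r$ and use the $\mathcal C_1$ bound and the decay of the kernel. Hence $|y|\le C$, and the Schauder estimates and \eqref{eq:tau} give $[y]_{\ell+2k}\le C$.

For $z$ we have
$$
|\nabla z(t)|\le C\int_t^1(s-t)^{-1/2k}s^{-1}ds\le C/r .
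$$
Testing the equation against a bump function of scale $r$ then bounds the oscillation of $z$ in time on the corresponding box. The Schauder estimates give $[z]_{\ell+2k}\le C$.

\emph{The $\mathcal C_2$ estimates.} Let $\chi$ be a standard cutoff equal to $1$ on $B(x,\rho)$ and supported in $B(x,2\rho)$. We apply \eqref{eq:forward} to $\chi y$ on $[\tau,\rho^{2k}]$. By the pointwise estimates, the extra source terms $[\cA,\chi]y$ and $F_0*\nabla\chi$ are bounded by $Cr/(\rho t)$. So the right side of \eqref{eq:forward} is at most $C\rho^n$, as required.

Likewise we apply \eqref{eq:backward}, with $t_1=\rho^{2k}$, to $\chi\cdot(z-z(x,t_1))$. This function is bounded by $C(1+\log(\rho/r))$, so the commutator is again bounded by $Cr/(\rho t)$. The right side of \eqref{eq:backward} is at most $C\rho^n$. \qed

\medskip\noindent{\bf Proof of Proposition \ref{prop:exist}.}
A product of two functions in $\mathcal C_2$ lies in $\mathcal C_1$, and the function $r$ lies in both spaces. The description (i)--(iii) therefore gives, on the unit ball of $\cX$,
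$$
\|\cN(U)-\cN(U')\|_\cY\le C\big(\|U\|_\cX+\|U'\|_\cX+\eps_1\big)\|U-U'\|_\cX,\qquad\cN(0)=0 .
$$
The off-diagonal linear terms are divergences, and they are bounded maps from $\cX$ to $\cY$. Given $U$, we solve the triangular linear system with source $\cN(U)$ one equation at a time, using Proposition \ref{prop:linear}. For small $\eps_1$ and $\eps$, this defines a contraction of a ball of radius $C\eps$ in $\cX$. Its fixed point is the solution.

Put $\mathsf u=r|y|+\sum_{j=1}^{2k}|r^j\nabla^jU|$ and $K^2=\sup_t\|y\|_{L^2}^2+J(U)^2$, so that $\|\mathsf u\|_{L^2(\varpi)}\le CK$. The decomposition of $F=\cN(U)$ described above satisfies
$$
|tF|+|r^{2k-1}F_0|\le C(\eps+\eps_1)\mathsf u,\qquad|tF_1|\le C\mathsf u^2+C\eps_1r\,\mathsf u .
$$
In particular $|y||tF_1|\le C(\eps+\eps_1)\mathsf u^2$. The integral estimates, applied in the triangular order, give $K^2\le C\sigma^2+C(\eps+\eps_1)K^2$. Hence $K\le C\sigma$. The bound on $z(\tau)$ now follows from Proposition \ref{prop:linear}(b). \qed

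\section{Monotonicity along the curves}\label{sec:mono}

Fix $0<\delta\le1/(4k+2)$. Choose an integer $L\ge n+2$ such that $\theta:=1/L\le\delta/2k$, and put $\ell=2kL$. From now on, multiplicative constants $C$ may depend on $b$. The letter $\eta$ denotes various exponents of the form $C(n,k,\ell)\eps$. We take $\eps$ so small that they are all at most $\delta/2$; this restriction does not depend on $b$.

We first undo the gauge. Let $\Phi_t$ be the diffeomorphisms with $\partial_t\Phi_t=-X\circ\Phi_t$ and $\Phi_1={\rm id}$. We have $|\nabla^jX|\le C\eps\,t^{-1}r^{1-j}$ for $j\le\ell+1$. Gronwall's inequality and induction on $j$ give
$$
|(d\Phi_t)^{-1}|\le Cr^{-\eta},\qquad|\nabla^jd\Phi_t|\le Cr^{-j-\eta}\quad(0\le j\le\ell).
$$
The bound on $|X|$ is integrable in $t$. Moreover, by Proposition \ref{prop:exist} and interpolation, $X\to0$ uniformly on each interval $[t_0,1]$ as $\sigma,\tau\to0$. Hence
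\begin{equation}\label{eq:id}
\Phi_\tau\to{\rm id}\quad\text{uniformly as }\sigma,\tau\to0 .
\end{equation}

Put $G=\Phi_t^*g$. For a smooth function $v$, independent of $t$, define
\begin{align*}
\text{for (I):}\quad&\varphi=0,&&N=e^{2kw}\circ\Phi_t,&&E_t(v)=\mu^{-1}\int vP_Gv\,dV_G,\\
\text{for (II):}\quad&\varphi=f\circ\Phi_t,&&N=1,&&E_t(v)=\int v^2Q_G\,e^\varphi dV_G .
\end{align*}
We write $E(v)$ for the same expression with $(b,0)$ in place of $(G,\varphi)$. Put $\Gamma=(G,\varphi)$, $V=\partial_t\Gamma$ and $\omega_t=e^\varphi dV_G$. Since $|z|\le C\eps(1+|\log t|)$, with a constant independent of $b$, we have
\begin{equation}\label{eq:pointwise}
|G^{\pm1}|+e^{|\varphi|}+N^{\pm1}\le Cr^{-\eta},\qquad|\nabla^jV|\le Ct^{-1}r^{-j-\eta}\quad(j\le\ell).
\end{equation}

\begin{definition}
The \emph{defect} of the curve is the finite measure $D$ on $M$ given by
$$
D(\Omega)=\int_\tau^1\!\!\int_\Omega N^{-1}|V|_G^2\,d\omega_t\,dt .
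$$
\end{definition}

The next proposition is the main estimate of the paper. The essential point is that the error is sublinear in the defect.

\begin{prop}\label{prop:mono}
Let $\Omega\subset M$ be open, let $\Omega_d$ be its $d$-neighbourhood, $0<d\le1$, and put $\cD=1+D(\Omega_d)$. For $v\in C_c^\infty(\Omega)$,
\begin{align}
\Big|E_\tau(v)-E(v)+\int v^2dD\Big|&\le Cd^{-4k^2}\sigma^\theta\cD^{1-\theta}\|v\|_{C^{2k}}^2,\label{eq:main}\\
|\omega_\tau-dV_b|(\Omega)&\le C\sigma^\theta\cD^{1-\theta}.\label{eq:mass}
\end{align}
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop:mono}.}
For dyadic $r$, let $T_r=[r^{2k},(2r)^{2k}]\cap[\tau,1]$. The Cauchy--Schwarz inequality and \eqref{eq:pointwise} give
\begin{equation}\label{eq:slab}
\int_{T_r}\|V\|_{L^2(\Omega_d)}dt\le C\cD^{1/2}r^{k-\eta}.
\end{equation}
The same integral is at most $C\sigma r^{-\eta}$, because $|tV|\le Cr^{-\eta}\,\mathsf u\circ\Phi_t$ and $\|\mathsf u\|_{L^2(\varpi)}\le C\sigma$. Combining the two bounds, we get
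\begin{equation}\label{eq:small}
\int_{T_r}\|V\|_{L^2(\Omega)}dt\le C\sigma^\theta\cD^{(1-\theta)/2}r^{k-\delta}.
\end{equation}

Next we apply the interpolation inequality $\|\nabla^j\psi\|_{L^2}\le C\|\psi\|_{L^2}^{1-\theta}\|\psi\|_{C^{jL}}^\theta$ to $\psi=\chi V$, where $\chi$ is a cutoff between $\Omega$ and $\Omega_d$. We use \eqref{eq:slab} and \eqref{eq:pointwise}, and then interpolate between $L^2$ and $L^\infty$. For $j\le2k$ and $p\ge2$ this gives
\begin{equation}\label{eq:interp}
\int_{T_r}\|\nabla^jV\|_{L^p(\Omega)}dt\le Cd^{-j}\cD^{(1-\theta)/p}\,r^{2k/p-j-\delta}.
\end{equation}
At the final time, Proposition \ref{prop:exist} and interpolation give
\begin{equation}\label{eq:final}
\|\Gamma(1)-(b,0)\|_{C^{2k}}\le C\sigma^{1/2}.
\end{equation}
For $1\le j\le2k-1$ take $p_j=2(2k-1)/j$. Summing \eqref{eq:interp} over the intervals between $t$ and $1$, we find
$$
\|\nabla^j\Gamma(t)\|_{L^{p_j}(\Omega)}\le Cd^{-j}\cD^{(1-\theta)/p_j}\,r^{-j(k-1)/(2k-1)-\delta}.
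$$
Let $\Pi$ be a product of derivatives of $\Gamma$ of total order at most $2k-1$, possibly the empty product. H\"older's inequality yields
\begin{equation}\label{eq:product}
\|\Pi(t)\|_{L^2(\Omega)}\le Cd^{-2k}\cD^{(1-\theta)/2}\,r^{1-k-(2k-1)\delta}.
\end{equation}

We now differentiate $E_t(v)$ and integrate by parts until no derivative falls on $V$. By \eqref{eq:grad}, the terms in which $v$ is not differentiated add up to $\int v^2\langle\mathsf G,V\rangle_G\,d\omega_t$. Here $\mathsf G=S_G$ for (I), and $\mathsf G=(S_{G,\varphi},Q_G)$ for (II). The equations (I) and (II) say that $\mathsf G=N^{-1}V+O(r^{-\eta})$. In each of the other terms, at least one of the $2k$ derivatives falls on $v$. When such a term is expanded using the connection of $b$, at most $2k-1$ derivatives fall on $\Gamma$. Therefore
$$
\Big|\frac d{dt}E_t(v)-\int v^2N^{-1}|V|_G^2\,d\omega_t\Big|\le Cr^{-\eta}\|v\|_{C^{2k}}^2\sum_\Pi\int_\Omega|\Pi||V|\,dV_b .
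$$
By \eqref{eq:small} and \eqref{eq:product}, the integral of the right side over $T_r$ is at most
$$
Cd^{-2k}\sigma^\theta\cD^{1-\theta}\|v\|_{C^{2k}}^2\,r^{1-(2k+1)\delta}.
$$
The exponent of $r$ is at least $1/2$. Summing over $r$ and using \eqref{eq:final} proves \eqref{eq:main}. Since $|\partial_t\omega_t|\le Cr^{-\eta}|V|\,dV_b$, the estimate \eqref{eq:mass} follows from \eqref{eq:small} and \eqref{eq:final} in the same way. \qed

\begin{definition}
Let $\Lambda\ge0$. A ball $B$ is \emph{$\Lambda$-good} if
$$
E_\tau(v)\ge-\Lambda\big(1+\omega_\tau(\operatorname{supp}v)\big)
$$
for all $v\in C_c^\infty(B)$ with $|v|\le1$.
\end{definition}

\begin{cor}\label{cor:good}
If $\rho\le1$ and $B(x,2\rho)$ is $\Lambda$-good, then $D(B(x,\rho))\le C_\Lambda\rho^{-A}$, where $A$ depends only on $k$ and $\theta$.
\end{cor}

\noindent{\bf Proof of Corollary \ref{cor:good}.}
Put $e(s)=1+D(B(x,s))$. For $\rho\le s<s'\le2\rho$ let $d=(s'-s)/2$. Apply Proposition \ref{prop:mono} with $\Omega=B(x,s+d)$ to a cutoff $v$ equal to $1$ on $B(x,s)$. With $A_0=4k^2+4k$, Young's inequality gives
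$$
e(s)\le C_\Lambda d^{-A_0}e(s')^{1-\theta}\le\tfrac12e(s')+C_\Lambda d^{-A_0/\theta}.
$$
Iterate this along $s_i=(2-\kappa^i)\rho$, where $\kappa<1$ satisfies $\kappa^{A_0/\theta}>1/2$. Since $e(2\rho)$ is finite, the claim follows with $A=A_0/\theta$. \qed

\section{Passing to the limit}\label{sec:limits}

Given metrics $g_j=e^{2w_{0,j}}b\,e^{h_{0,j}}$ that are $\eps_0$-close to $b$, we apply Proposition \ref{prop:exist} with initial times $\tau_j\to0$. We write $E_j$, $\omega_j$, $\Phi_j$ and $w_j$ for the corresponding objects at time $\tau_j$, and $D_j$ for the defect. If $g_j\to b$ in $L^1$, then $\sigma_j\to0$. In the proofs of Theorems \ref{thm:Q} and \ref{thm:eig} we take $\delta=1/(4k+2)$.

\medskip\noindent{\bf Proof of Theorem \ref{thm:Q}.}
Fix a point $x$. Embed a neighbourhood of $x$ in a closed manifold, extend $b$, and replace $g_j$ by $b+\chi(g_j-b)$ for a cutoff $\chi$. We may thus assume that $M$ is closed and that $Q_{g_j}\ge q$ on a ball $B(x,3\rho)$ where $q$ is bounded.

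We use system (II), so that $g(\tau_j)=g_j$. By \eqref{eq:id}, for large $j$ and all $v\in C_c^\infty(B(x,2\rho))$,
$$
E_j(v)\ge\int v^2\,(q\circ\Phi_j)\,d\omega_j .
$$
So $B(x,2\rho)$ is $\Lambda$-good for a fixed $\Lambda$, and $D_j(B(x,\rho))$ is bounded by Corollary \ref{cor:good}. Now let $v\in C_c^\infty(B(x,\rho/2))$. By \eqref{eq:mass} and \eqref{eq:id}, the right side tends to $\int v^2q\,dV_b$. By \eqref{eq:main}, the upper limit of the left side is at most $\int v^2Q_b\,dV_b$. As $v$ is arbitrary, $Q_b(x)\ge q(x)$. \qed

\medskip
In the rest of the paper $\mu>0$, and we use system (I). Then $g(\tau_j)$ is conformal to $g_j$. Define the linear maps
$$
\iota_jv=e^{\mu(w_j-w_{0,j})}\,v\circ\Phi_j^{-1}.
$$
They preserve disjointness of supports. By \eqref{eq:cov},
\begin{equation}\label{eq:transfer}
\int\iota_jv\;P_{g_j}\iota_jv\,dV_{g_j}=\mu E_j(v),\qquad\|\iota_jv\|_{L^{2^\sharp}(g_j)}=\|v\|_{L^{2^\sharp}(\omega_j)}.
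\end{equation}

\begin{claim}\label{claim:Z}
Suppose that $\lambda_{m+1}(P_{g_j})$ is bounded below.
\begin{enumerate}
\item[(a)] For every $j$ and $\rho\le1$, the complement of some $m$ balls of radius $4\rho$ has $D_j$-measure at most $C\rho^{-A-n}$.
\item[(b)] After passing to a subsequence, there is a set $Z$ of at most $m$ points such that $D_j$ is bounded on each compact subset of $M\setminus Z$.
\end{enumerate}
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:Z}.}
A ball that is not $\Lambda$-good supports a function $v$ with $E_j(v)<-\Lambda\|v\|^2_{L^{2^\sharp}(\omega_j)}$. The volumes of the $g_j$ are bounded, so by \eqref{eq:transfer} and H\"older's inequality the Rayleigh quotient of $\iota_jv$ is less than $-\Lambda/C$. If $\Lambda$ is large, the min-max principle shows that there are at most $m$ disjoint such balls.

Take a maximal disjoint family of such balls of radius $2\rho$, and double their radii. If $x$ lies outside the doubled balls, then $B(x,2\rho)$ is $\Lambda$-good. Corollary \ref{cor:good} and a covering argument give (a).

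For (b), pass to a subsequence along which the centres converge for every dyadic $\rho$. Let $Z$ be the set of points that have no neighbourhood on which $D_j$ is bounded. For every dyadic $\rho$, it is covered by $m$ closed balls of radius $5\rho$. Hence it has at most $m$ points. \qed

\medskip\noindent{\bf Proof of Theorem \ref{thm:eig}.}
Pass to a subsequence along which $\lambda_i(P_{g_j})$ tends to its upper limit. We may assume that this limit is not $-\infty$, and apply Claim \ref{claim:Z}(b). For $v\in C_c^\infty(M\setminus Z)$, Proposition \ref{prop:mono} and \eqref{eq:transfer} give
\begin{equation}\label{eq:limsup}
\limsup_j\int\iota_jv\;P_{g_j}\iota_jv\,dV_{g_j}\le\int vP_bv\,dV_b,\qquad\|\iota_jv\|_{L^{2^\sharp}(g_j)}\to\|v\|_{L^{2^\sharp}(b)}.
\end{equation}
By Proposition \ref{prop:exist}, $w_j\to0$ in $L^1$. Together with \eqref{eq:id}, this shows that $\iota_jv\to v$ in measure. Since $2^\sharp>2$, it follows that $\iota_jv\to v$ in $L^2$, and that $\|\iota_jv\|_{L^2(g_j)}\to\|v\|_{L^2(b)}$. All these statements are uniform on the unit sphere of any finite-dimensional subspace of $C_c^\infty(M\setminus Z)$.

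As $2k<n$ and $Z$ is finite, $C_c^\infty(M\setminus Z)$ is dense in $H^k(M)$. So for each $\gamma>0$ it has an $i$-dimensional subspace on which the Rayleigh quotient of $P_b$ is at most $\lambda_i(P_b)+\gamma$. Applying the min-max principle to the image of this subspace under $\iota_j$ proves the first inequality.

For the second, we may similarly assume that $Y_k(g_j)$ is bounded below. By \eqref{eq:transfer}, every ball is then $\Lambda$-good for a fixed $\Lambda$, so $D_j(M)$ is bounded. Hence \eqref{eq:limsup} holds for all $v\in C^\infty(M)$, and the inequality follows. \qed

\section{The number of negative eigenvalues}\label{sec:negative}

Claim \ref{claim:Z} does not require the metrics to converge. We use it now to produce a convergent subsequence.

\medskip\noindent{\bf Proof of Theorem \ref{thm:compact}.}
Choose $\delta$ in Section \ref{sec:mono} smaller than $k-s$. Since $\lambda_{m+1}(P_{g_j})\ge0$, Claim \ref{claim:Z} applies. Let $G_j(t)$ be the curves of Section \ref{sec:mono} and $V_j$ their velocities. The metric $G_j(\tau_j)$ lies in $\Phi_j^*[g_j]$. For each fixed $t>0$, the sequences $G_j(t)^{\pm1}$ are precompact in $C^k$, by \eqref{eq:pointwise}. It is therefore enough to show that $G_j(t)^{\pm1}-G_j(\tau_j)^{\pm1}$ is small in the required norms, uniformly in $j$, when $t\ge\tau_j$ is small.

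Let $\chi\in C_c^\infty(M\setminus Z)$. By \eqref{eq:interp} for the exponent $2$, and interpolation between $L^2$ and $H^k$,
$$
\int_{T_r}\|\chi V_j\|_{H^s}dt\le C_\chi\,r^{k-s-\delta}.
$$
This is summable over dyadic $r$, and gives the convergence in $H^s_{\rm loc}(M\setminus Z)$.

For the global statement we use Claim \ref{claim:Z}(a) outside the $m$ exceptional balls, and \eqref{eq:pointwise} inside them. We get
$$
\int_{T_r}\|V_j\|_{L^1(M)}dt\le Cr^{-\eta}\big(r^k\rho^{-(A+n)/2}+m\rho^n\big).
$$
Take $\rho=r^{1/(A+n)}$. The right side is then at most $Cr^{\gamma-\eta}$, where $\gamma>0$ depends only on $n$ and $A$. Now interpolate with the $L^\infty$ bound in \eqref{eq:pointwise}, and use $\partial_tG^{-1}=-G^{-1}VG^{-1}$. This gives
$$
\int_{T_r}\|\partial_tG_j^{\pm1}\|_{L^p(M)}dt\le Cr^{\gamma/p-\eta},
$$
which is summable if $\eps_0$ is small.

So far $\Phi_j$ and $w_j$ are only of class $C^\ell$. Replacing them by sufficiently close smooth approximations gives $\Psi_j$ and $G_j$. \qed

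\medskip
We can now describe the invariant $\nu_1$ of \cite{GHJL} on a completion. Let $\mathcal C^0(M)$ be the space of continuous conformal structures on $M$ with the uniform distance. It is the completion of the space of smooth ones. For $\mathfrak c\in\mathcal C^0(M)$, let $\bar\nu(\mathfrak c)$ be the least value of $\liminf\nu_1(g_j)$ over all sequences of smooth classes $[g_j]\to\mathfrak c$. We shall use Lohkamp's theorem \cite{Lo} that, for every $K$, the metrics with $R_g<-K$ are $C^0$-dense.

\begin{cor}\label{cor:completion}
The function $\bar\nu$ is a lower semicontinuous extension of $\nu_1$. Every point of $\mathcal C^0(M)$ is the limit of some sequence with $\nu_1(g_j)\to\infty$. For a residual set of points, every approximating sequence has $\nu_1(g_j)\to\infty$.
\end{cor}

\noindent{\bf Proof of Corollary \ref{cor:completion}.}
The function $\bar\nu$ is lower semicontinuous by its definition, and it extends $\nu_1$ by Theorem \ref{thm:eig}. By Lohkamp's theorem and the min-max principle, the smooth classes with $\nu_1>m$ are dense for each $m$. Hence the open sets $\{\bar\nu>m\}$ are dense, and their intersection is residual. \qed

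\subsection{Example: the operators $-\Delta_g+cR_g$}
We finish by proving the statement in Remark \ref{rem:constants}. Put $L_{g,c}=-\Delta_g+cR_g$.

\begin{prop}\label{prop:threshold}
Let $M$ be closed, of dimension $n\ge3$. If $c\ge c_n$, then each $\lambda_i(L_{g,c})$ is upper semicontinuous in the $C^0$ topology. If $c<c_n$ and $c\ne0$, then every metric $b$ is a uniform limit of metrics $g_j$ with $\lambda_1(L_{g_j,c})\to+\infty$.
\end{prop}

\noindent{\bf Proof of Proposition \ref{prop:threshold}.}
With $\kappa=c/c_n$ we have
\begin{equation}\label{eq:split}
\int uL_{g,c}u\,dV_g=\kappa\int uP_{1,g}u\,dV_g+(1-\kappa)\int|du|_g^2\,dV_g .
\end{equation}
Let $\kappa\ge1$ and $g_j\to b$ uniformly. If $\lambda_i(L_{g_j,c})$ is bounded below, then so is $\lambda_i(P_{1,g_j})$, and we have \eqref{eq:limsup}. Since $\iota_jv\to v$ in $L^2$ and the Dirichlet integral is lower semicontinuous, the first inequality in \eqref{eq:limsup} also holds for $L_{g_j,c}$. The proof of Theorem \ref{thm:eig} now applies.

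For $c<0$ the assertion follows from Lohkamp's theorem. Let $0<\kappa<1$. Take a Morse function $F$, and put $\psi_j=j^{-1/2}\sin(jF)$ and $g_j=e^{4\psi_j/(n-2)}b$. By \eqref{eq:cov}, the form \eqref{eq:split} for $g_j$ equals
$$
\int\big(\kappa|du+u\,d\psi_j|^2+(1-\kappa)|du|^2+cR_bu^2\big)e^{2\psi_j}dV_b .
$$
Suppose that it is bounded above along a subsequence of functions $u_j$ of unit $L^2$ norm. Then the $u_j$ are bounded in $H^1$, so we may assume that $u_j\to u\ne0$ in $L^2$. Also $\int u_j^2|d\psi_j|^2dV_b$ is bounded. But
$$
j^{-1}\int u_j^2|d\psi_j|^2dV_b\to\frac12\int u^2|dF|^2dV_b>0,
$$
which is a contradiction. \qed

\medskip
Two questions are left open. We do not know whether Theorem \ref{thm:compact} has an analogue when the distance from $g_j$ to $b$ is bounded but not small. We also do not know whether Theorem \ref{thm:eig} holds for the eigenvalues of the critical operator $P_{n/2,g}$, for which system (I) degenerates.

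\end{document}
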